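\documentclass[11pt]{amsart}
\usepackage{amssymb, enumerate, hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\kl}{kl}

\begin{document}

\title{Independence number of hypergraphs without loose triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Ajtai, Koml\'os and Szemer\'edi and of Kim, the Ramsey number of a triangle versus a clique on $t$ vertices has order $t^2/\log t$. We prove the corresponding result for hypergraphs: for every fixed $k\ge 3$, the Ramsey number of the $k$-uniform loose triangle versus a clique on $t$ vertices has order $t^{3/2}/\sqrt{\log t}$. Equivalently, the smallest independence number of a $k$-graph on $n$ vertices with no loose triangle has order $n^{2/3}(\log n)^{1/3}$.

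The problem goes back to Kostochka, Mubayi and Verstra\"ete, who proved the lower bound $t^{3/2}/(\log t)^{3/4+o(1)}$. The best previous upper bound, due to Basu, Dhawan and Methuku, was $O(t^{3/2}/\sqrt{\log\log t})$. Our upper bound comes from an entropy argument that needs no assumption on the degrees of pairs. Our lower bound comes from a randomly twisted product of two finite geometries.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{History and main results}

Let $H$ be a $k$-uniform hypergraph, or \emph{$k$-graph} for short. A set of vertices is \emph{independent} if no edge of $H$ lies inside it, and $\alpha(H)$ denotes the maximum size of such a set. If $H$ has $n$ vertices and average degree at most $d$, where $d\ge1$, then random sampling followed by deletion gives the bound of Spencer \cite{Sp},
\begin{equation}\label{eq:spencer}
\alpha(H)\ge \Big(1-\frac1k\Big)\frac{n}{d^{1/(k-1)}}.
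\end{equation}

Much of the work on independent sets asks which local restrictions improve \eqref{eq:spencer}, and by how much. For triangle-free graphs, Ajtai, Koml\'os and Szemer\'edi \cite{AKS} gained a factor of order $\log d$. Neighborhoods in such graphs are independent, so it follows that every triangle-free graph on $n$ vertices has an independent set of size $\Omega(\sqrt{n\log n})$. Kim \cite{Kim} showed that this is best possible. In the language of Ramsey numbers,
\begin{equation}\label{eq:r3t}
R(K_3,K_t)=\Theta\Big(\frac{t^2}{\log t}\Big).
\end{equation}

For $k\ge 3$, a logarithmic gain was first obtained by Ajtai, Koml\'os, Pintz, Spencer and Szemer\'edi \cite{AKPSS} for hypergraphs of girth at least five. Duke, Lefmann and R\"odl \cite{DLR} extended it to \emph{linear} hypergraphs, in which no two edges share more than one vertex.

\begin{theorem}[\cite{AKPSS,DLR}]\label{thm:AKPSS}
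Fix $k\ge3$ and let $d\ge 2$. Every linear $k$-graph $H$ on $n$ vertices with average degree at most $d$ satisfies $\alpha(H)=\Omega\big(n(\log d/d)^{1/(k-1)}\big)$.
\end{theorem}

The difficulty grows when many edges may pass through the same pair. If a $3$-graph has maximum degree $d$ and each pair lies in at most $\sqrt d/f$ edges, then a theorem of Cooper and Mubayi \cite{CM16} improves \eqref{eq:spencer} by a factor of order $\sqrt{\log f}$. R\"odl, Sales and Zhao \cite{RSZ} showed that the full gain of Theorem~\ref{thm:AKPSS} can survive when $f$ is only a power of $\log d$, provided that certain cycles of lengths three and four are absent. For $k\ge4$, assuming only a bound on the degrees of $(k-2)$-sets, they obtained an iterated logarithm in place of the logarithm.

\medskip
This paper is about the hypergraph version of \eqref{eq:r3t}, where one triangle is forbidden and no degree is restricted. Three sets form a \emph{loose triangle} (or linear $3$-cycle) if any two of them share exactly one vertex and no vertex lies in all three. We write $C_3^k$ for the $k$-uniform loose triangle. The Ramsey number $R(C_3^k,K_t^k)$ is the least $n$ such that every $k$-graph on $n$ vertices contains a loose triangle or an independent set of size $t$. Kostochka, Mubayi and Verstra\"ete determined it up to a power of $\log t$.

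\begin{theorem}[Kostochka, Mubayi, Verstra\"ete \cite{KMV}]\label{thm:KMV}
For every fixed $k\ge 3$,
\[
\frac{t^{3/2}}{(\log t)^{3/4+o(1)}}\le R(C_3^k,K_t^k)=O(t^{3/2}).
\]
For $k=3$ the lower bound is $\Omega\big(t^{3/2}/(\log t)^{3/4}\big)$.
\end{theorem}

By analogy with \eqref{eq:r3t}, they conjectured that $R(C_3^k,K_t^k)=o(t^{3/2})$; see also the survey \cite[Section 8.3]{MS}. The conjecture was recently confirmed, with an iterated logarithm as the saving.

\begin{theorem}[Basu, Dhawan, Methuku \cite{BDM}]\label{thm:BDM}
For every fixed $k\ge3$, we have $R(C_3^k,K_t^k)=O\big(t^{3/2}/\sqrt{\log\log t}\big)$.
\end{theorem}

We show that neither of the best known bounds is tight, and we determine the order of magnitude in every uniformity.

\begin{theorem}\label{thm:main}
For every fixed $k\ge 3$,
\[
R(C_3^k,K_t^k)=\Theta\Big(\frac{t^{3/2}}{\sqrt{\log t}}\Big).
\]
\end{theorem}

In particular, the order does not depend on $k$, even in its logarithmic factor. We prove Theorem~\ref{thm:main} in the form of the next two statements.

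\begin{theorem}\label{thm:upper}
Fix $k\ge3$. Every $k$-graph $H$ on $n$ vertices with no loose triangle satisfies $\alpha(H)=\Omega\big(n^{2/3}(\log n)^{1/3}\big)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Fix $k\ge 3$. For every sufficiently large $n$ there is a $k$-graph $H$ on $n$ vertices with no loose triangle and with $\alpha(H)=O\big(n^{2/3}(\log n)^{1/3}\big)$.
\end{theorem}

As in \cite{KMV} and \cite{NV}, the construction for Theorem~\ref{thm:lower} places random stars in a triangle-free point-line geometry. Ideally one would use a generalized quadrangle with about $s$ points on each line and about $s\log s$ lines through each point, but no such quadrangle is known. We replace it by the product of a large geometry, with $Q$ points on a line and $Q$ lines through a point, and a small one, with $q$ points on a line and $q^2$ lines through a point. Here $q$ has order $\log Q$. The plain product has large independent sets of two kinds. We destroy one kind by random shifts, and the other by reserving half of the small lines for edges inside the fibers. The idea of starting from a blow-up was suggested by the recent constructions for $R(K_3,K_t)$ in \cite{CJMS,HHKP}.

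\subsection{Other results and technical theorem}

The chromatic number of a hypergraph is the least number of independent sets that cover its vertices. Theorems~\ref{thm:upper} and~\ref{thm:lower} determine how large it can be.

\begin{corollary}\label{cor:chi}
For fixed $k\ge3$, the maximum chromatic number of a $k$-graph on $n$ vertices with no loose triangle is $\Theta\big((n/\log n)^{1/3}\big)$.
\end{corollary}

For every $k$, we reduce Theorem~\ref{thm:upper} to the following statement about $3$-graphs.

\begin{theorem}\label{thm:tech}
Let $d\ge2$, and let $H$ be a $3$-graph on $n$ vertices with average degree at most $d$ and no loose triangle. Then $\alpha(H)=\Omega\big(n\sqrt{\log d/d}\,\big)$.
\end{theorem}

Cooper and Mubayi \cite{CM15} proved this bound, and its coloring version, when $H$ also avoids the triangles $\{abc,abd,acd\}$ and $\{abc,abd,cde\}$. Li and Postle \cite{LP} extended their theorem to higher rank. The $3$-uniform case of the technical theorem in \cite{RSZ} forbids loose triangles and further short cycles, and it requires pairs to have degree $O(\sqrt d/(\log d)^4)$. These results do not cover the hypergraphs that matter here. The $3$-graphs of Theorem~\ref{thm:lower} contain many copies of $\{abc,abd,acd\}$, and their pairs have degrees up to order $\sqrt{d/\log d}$.

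The proof of Theorem~\ref{thm:tech} studies a random independent set, following Shearer \cite{Sh} and Alon \cite{Alon}. We use the distribution introduced by Verstra\"ete and Wilson \cite{VW} for linear hypergraphs, which penalizes pairs that lie in an edge. Their local computation relies on linearity. We replace it by an entropy inequality, Lemma~\ref{lem:del}, which bounds the cost of deleting the vertices that block a given vertex, however the blocking edges overlap.

\medskip
In Section~\ref{sec:upper} we derive Theorem~\ref{thm:upper} from Theorem~\ref{thm:tech}, and we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:chi}. Section~\ref{sec:lower} gives the construction for Theorem~\ref{thm:lower} and can be read on its own. In Section~\ref{sec:key} we reduce Theorem~\ref{thm:tech} to a key lemma, which is proved in Section~\ref{sec:proofkey}.

\medskip
\textbf{Notation.} We treat a hypergraph as a family of sets, so $|H|$ is its number of edges, and $H[U]$ is the family of edges contained in $U$. The number of edges containing a set $S$ is $\deg_H(S)$. We abbreviate $\{u,v\}$ to $uv$ and $\{u,v,w\}$ to $uvw$. Logarithms are natural. Implied constants depend only on $k$, and we do not optimize them.

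\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:upper} and Corollary~\ref{cor:chi}}\label{sec:upper}

We begin with the two consequences of Theorems~\ref{thm:upper} and~\ref{thm:lower}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $C>0$ is fixed and $n=\lceil Ct^{3/2}/\sqrt{\log t}\rceil$, then
\[
n^{2/3}(\log n)^{1/3}=(1+o(1))\,(3/2)^{1/3}C^{2/3}\,t .
\]
For a large enough $C$, Theorem~\ref{thm:upper} gives $R(C_3^k,K_t^k)\le n$. For a small enough $C$, Theorem~\ref{thm:lower} gives $R(C_3^k,K_t^k)>n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chi}]
Put $g(n)=(n/\log n)^{1/3}$. The hypergraph of Theorem~\ref{thm:lower} has chromatic number at least $n/\alpha(H)=\Omega(g(n))$. For the upper bound, as long as more than $n/2$ vertices are uncolored, Theorem~\ref{thm:upper} provides a new color class of size $\Omega(n/g(n))$. Hence $O(g(n))$ colors suffice to halve the number of uncolored vertices. Since $g(n/2)\le 0.9\,g(n)$ for large $n$, repeating this uses $O(g(n))$ colors in total.
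\end{proof}

Theorem~\ref{thm:upper} will follow from Theorem~\ref{thm:tech} and the next lemma. The lemma replaces $H$ by a $3$-graph, up to three families that are small enough to be removed by sampling.

\begin{lemma}\label{lem:cover}
Let $H$ be a $k$-graph on $n$ vertices with no loose triangle, where $k\ge3$, and put $\alpha=\alpha(H)$. There are families $\cF_i$ of $i$-subsets of $V(H)$, for $2\le i\le 5$, such that every edge of $H$ contains a member of one of them, $\cF_3$ has no loose triangle, and
\[
|\cF_2|=O(n^{5/9}\alpha),\qquad |\cF_3|=O(n\alpha),\qquad |\cF_4|=O(n^{11/9}\alpha),\qquad |\cF_5|=O(n^2).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $n$ be large and put $\tau=n^{2/3}(\log n)^{1/3}$. We may assume that $\alpha(H)\le\tau$. Apply Lemma~\ref{lem:cover}, and let $C\geq 1$ be a constant with $|\cF_3|\le Cn\tau$. Put
\[
p=n^{-3/10}\qquad\text{and}\qquad d=12Cp^2\tau=n^{1/15+o(1)}.
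\]
Form a set $U_0$ by taking each vertex independently with probability $p$. The expected number of members of $\cF_2\cup\cF_4\cup\cF_5$ inside $U_0$ is at most
\[
pn\cdot\big(p\,n^{2/9+o(1)}+p^3n^{8/9+o(1)}+O(p^4n)\big)=o(pn).
\]
By Markov's inequality, the expected number of vertices of degree more than $d$ in $\cF_3[U_0]$ is at most $3p^3|\cF_3|/d\le pn/4$. Delete these vertices, and delete one vertex from each member of $\cF_2\cup\cF_4\cup\cF_5$ inside $U_0$. For some outcome, the remaining set $U$ has at least $pn/2$ vertices.

Every independent set of $\cF_3[U]$ is independent in $H$. So Theorem~\ref{thm:tech} gives
\[
\alpha(H)=\Omega\Big(pn\sqrt{\frac{\log d}{d}}\Big)=\Omega\Big(n\sqrt{\frac{\log n}{\tau}}\Big)=\Omega(\tau).\qedhere
\]
\end{proof}

It remains to prove Lemma~\ref{lem:cover}. Replacing sunflowers by their kernels is a standard device, and the bound on $|\cF_3|$ follows arguments of \cite{KMV} and \cite{Mer}. The further point is the polynomial saving for $\cF_4$.

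\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Call a set $S$ of at least two vertices a \emph{core} if, for every set $W$ of at most $3k$ vertices outside $S$, some edge of $H$ contains $S$ and avoids $W$. Every edge is a core. No three cores form a loose triangle, because we could extend them, one at a time, to a loose triangle of $H$. Let $G$ be the graph formed by the cores of size two. Then $G$ is triangle-free.

An \emph{atom} is a set that is minimal under inclusion among the cores of size at least three. Every edge of $H$ contains an atom. We claim that for some constant $b=b(k)$,
\begin{equation}\label{eq:light}
\text{every pair that is not in $G$ lies in at most $b$ atoms.}
\end{equation}
Indeed, suppose that a pair $P$ lies in sufficiently many atoms. By the sunflower lemma \cite{ER}, there are $3k+1$ of them whose pairwise intersections all equal one set $P'\supseteq P$. Any $3k$ vertices outside $P'$ are avoided by one of these atoms, so $P'$ is a core. As $P'$ is a proper subset of an atom, it has size two. Thus $P=P'\in G$.

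In each atom $S$ we fix three distinct vertices $x=x(S)$, $y=y(S)$ and $z=z(S)$ such that
\begin{equation}\label{eq:label}
yx\notin G,\qquad\text{and either}\quad yz\notin G\quad\text{or}\quad zx\in G.
\end{equation}
If $G[S]$ contains a path with two edges, we take it as $y,z,x$. Otherwise $G[S]$ is a matching. Then some $y\in S$ has two non-neighbors in $S$, and we take them as $x$ and $z$. When $|S|=4$, we denote the fourth vertex of $S$ by $w(S)$. By \eqref{eq:light} and \eqref{eq:label}, there are at most $bn^2$ atoms.

\begin{claim}\label{cl:nbhd}
Let $\cA$ be a nonempty family of atoms of the same size $r\in\{3,4\}$. There is a subfamily $\cA'$ of size at least $|\cA|/((4b+1)n)$ with the following properties. The vertex $y(S)$ is the same for all $S\in\cA'$, and the vertices $x(S)$ are distinct. Moreover, let $X=\{x(S):S\in\cA'\}$. If an edge of $H[X]$ contains $x(S)$ and $x(S')$ for distinct $S,S'\in\cA'$, then $r=4$ and $w(S)=w(S')$.
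\end{claim}

\begin{proof}
Some vertex $y$ equals $y(S)$ for at least $|\cA|/n$ members $S$ of $\cA$. Among these members, draw an arc from $S$ to $S'\ne S$ if $x(S)\in S'$, or if $z(S)\in S'$ and $yz(S)\notin G$. By \eqref{eq:light}, all out-degrees are at most $2b$. By Tur\'an's theorem, there is a subfamily $\cA'$ of the required size that spans no arc. In particular, the vertices $x(S)$ are distinct, and $S\cap X=\{x(S)\}$ for all $S\in\cA'$.

Let $e\in H[X]$ contain $x(S)$ and $x(S')$. Suppose that $z(S)\in S'$. Since there is no arc, $yz(S)\in G$, and hence $z(S)x(S)\in G$ by \eqref{eq:label}. Now the cores $z(S)x(S)$, $S'$ and $e$ form a loose triangle, which is impossible. So $z(S)\notin S'$, and likewise $z(S')\notin S$. Finally, $S\cap S'\neq\{y\}$, since otherwise $S$, $S'$ and $e$ would form a loose triangle. The only remaining possibility is that $r=4$ and $w(S)=w(S')$.
\end{proof}

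Let $\cF_3$ be the family of atoms of size three. It has no loose triangle. For $\cA=\cF_3$, the set $X$ in Claim~\ref{cl:nbhd} is independent, and so $|\cF_3|\le(4b+1)n\alpha$.

Let $\cF_5$ consist of one $5$-subset of each atom of size at least five. Then $|\cF_5|\le bn^2$.

Put $s=\lceil n^{2/3}\rceil$. Let $\cF_4$ be a maximal family of atoms of size four in which every pair has degree at most $s$. Let $\cF_2$ be the family of pairs of degree exactly $s$ in $\cF_4$. By maximality, every atom of size four belongs to $\cF_4$ or contains a member of $\cF_2$. Hence every edge of $H$ contains a member of some $\cF_i$.

We may assume that $\cF_4$ is nonempty. Apply Claim~\ref{cl:nbhd} to $\cA=\cF_4$, and split $X$ into the classes $X_v=\{x(S):S\in\cA',\ w(S)=v\}$. The atoms that define $X_v$ share a pair, so $|X_v|\le s$. Every edge of $H[X]$ lies inside one class. By the upper bound in Theorem~\ref{thm:KMV}, each class $X_v$ contains an independent set of size $\Omega(|X_v|^{2/3})=\Omega(|X_v|s^{-1/3})$. The union of these sets is independent, so
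\[
\alpha=\Omega\big(|X|s^{-1/3}\big)=\Omega\big(|\cF_4|\,n^{-11/9}\big).
\]
This is the required bound on $|\cF_4|$. It also gives $|\cF_2|\le 6|\cF_4|/s=O(n^{5/9}\alpha)$.
\end{proof}

\section{Preliminary results and random construction}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Fix $k\ge3$, put $K=8k+16$, and let $n$ be large. By Bertrand's postulate, there are primes $q$ and $Q$ with
\begin{equation}\label{eq:primes}
160kK^2\log n\le q\le 320kK^2\log n\qquad\text{and}\qquad n\le q^4Q^3\le 8n.
\end{equation}
Since $n$ is large, $q$ is odd and $q^4\le Q\le n$. Put
\begin{equation}\label{eq:mt}
m=2kq^3\qquad\text{and}\qquad t=KmQ^2=O\big(n^{2/3}(\log n)^{1/3}\big).
\end{equation}
We will construct a $k$-graph on $q^4Q^3$ vertices with no loose triangle and no independent set of size $t$. Any $n$ of its vertices then induce the hypergraph required by Theorem~\ref{thm:lower}.

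\subsection{Preliminary results}

Let $\theta$ be a non-square in $\F_q$, and define
\[
\cD=\{(1,a,b,a^2-\theta b^2):a,b\in\F_q\}\subseteq\F_q^4,\qquad
\cE=\{(1,a,a^2):a\in\F_Q\}\subseteq\F_Q^3 .
\]
A \emph{short line} is an affine line of $\F_q^4$ with direction in $\cD$. A \emph{long line} is an affine line of $\F_Q^3$ with direction in $\cE$. These are affine parts of classical generalized quadrangles (see \cite{PT}). We verify the few properties that we need.

\begin{lemma}\label{lem:geom}
\begin{enumerate}[(i)]
\item If three distinct points are pairwise joined by short lines, then these three lines coincide. The same holds for long lines.
\item A hyperplane through the origin contains at most $2q$ vectors of $\cD$ in $\F_q^4$, and at most $2$ vectors of $\cE$ in $\F_Q^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any three vectors of $\cE$ are linearly independent, by the Vandermonde determinant. The same is true for $\cD$. Indeed, a dependence would give three points on a line of $\F_q^2$ at which $a^2-\theta b^2$ agrees with an affine function. But on every line this form is a quadratic polynomial with nonzero leading coefficient, because $\theta$ is not a square.

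In (i), the three difference vectors sum to zero. So two of the three directions are equal, and the points are collinear. Part (ii) holds because a nonzero polynomial of degree at most two has at most $2q$ zeros in $\F_q^2$, and at most two zeros in $\F_Q$.
\end{proof}

The next lemma is the usual second moment estimate for such geometries. We write $w(L)=\sum_{x\in L}w(x)$.

\begin{lemma}\label{lem:var}
Let $p$ be a prime, and let $\mathcal Z$ be a set of pairwise non-parallel nonzero vectors in $\F_p^r$, at most $h$ of which lie in any hyperplane through the origin. If $w\colon\F_p^r\to\mathbb R$ has average $\bar w$, then
\[
\sum_L\big(w(L)-p\bar w\big)^2\le hp\sum_x w(x)^2,
\]
where $L$ runs over all affine lines with direction in $\mathcal Z$.
\end{lemma}

\begin{proof}
Put $f=w-\bar w$ and $\hat f(\xi)=\sum_xf(x)e^{2\pi i\,\xi\cdot x/p}$, so that $\hat f(0)=0$. For $z\in\mathcal Z$, the function $x\mapsto\sum_{a\in\F_p}f(x+az)$ has Fourier transform $p\hat f(\xi)$ if $\xi\cdot z=0$, and $0$ otherwise. By Parseval's identity, the sum of $f(L)^2$ over the lines of direction $z$ is $p^{1-r}\sum_{\xi\cdot z=0}|\hat f(\xi)|^2$. Summing over $z$, we get at most $hp^{1-r}\sum_\xi|\hat f(\xi)|^2=hp\sum_xf(x)^2\le hp\sum_xw(x)^2$.
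\end{proof}

Split $\cD$ into sets $\cD_0$ and $\cD_1$ of sizes $(q^2-1)/2$ and $(q^2+1)/2$. A short line has \emph{type $i$} if its direction is in $\cD_i$. There are $q^3$ short lines in each direction. For $X\subseteq\F_q^4$ and $z\in\cD$, let $\ell_z(X)$ be the number of lines of direction $z$ that meet $X$.

\begin{lemma}\label{lem:proj}
If $X\subseteq\F_q^4$ and $|X|\le m$, then $\sum_{z\in\cD_1}\ell_z(X)\ge|\cD_1||X|/(2k+4)$.
\end{lemma}

\begin{proof}
All sums below are over the short lines $L$ of type $1$. We have $\sum_L|X\cap L|=|\cD_1||X|$. By Lemma~\ref{lem:var} with $h=2q$,
\[
\sum_L|X\cap L|^2=\sum_L\Big(|X\cap L|-\frac{|X|}{q^3}\Big)^2+\frac{|\cD_1||X|^2}{q^3}\le 2q^2|X|+2k|\cD_1||X|\le(2k+4)|\cD_1||X|.
\]
The lemma now follows from the Cauchy--Schwarz inequality.
\end{proof}

The lines of type $0$ are used to build a small hypergraph.

\begin{lemma}\label{lem:inner}
One can choose a point, called the center, on each short line of type $0$ so that the following holds. Let $H_0$ be the $k$-graph on $\F_q^4$ whose edges are the $k$-sets that lie on a short line of type $0$ and contain its center. Then $\alpha(H_0)<m$.
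\end{lemma}

\begin{proof}
Choose the centers uniformly and independently, and fix a set $X$ of size $m$. If a line $L$ of type $0$ has $|X\cap L|\ge k$, then $X\cap L$ contains an edge with probability $|X\cap L|/q$. Hence $X$ is independent with probability at most
\[
\exp\Big(-\sum_L\frac{|X\cap L|-k}{q}\Big)=\exp\Big(-\frac{|\cD_0|(m-kq^3)}{q}\Big)\le e^{-qm/5}.
\]
There are at most $q^{4m}$ sets $X$, and $q^4<e^{q/5}$ because $q$ is large.
\end{proof}

\subsection{Random construction}

We define a random $k$-graph $H$ on $V=\F_Q^3\times\F_q^4$. The sets $\{P\}\times\F_q^4$, for $P\in\F_Q^3$, are called \emph{fibers}. There are two kinds of edges.

\medskip
\noindent\textbf{Inner edges.} Each fiber carries a copy of the fixed hypergraph $H_0$ from Lemma~\ref{lem:inner}. That is, $\{P\}\times e$ is an edge for all $P\in\F_Q^3$ and $e\in H_0$.

\medskip
\noindent\textbf{Outer edges.} For every long line $\Lambda$ and every $P\in\Lambda$, choose a \emph{shift} $\sigma_{\Lambda,P}\in\F_q^4$ uniformly at random. For $P\in\Lambda$, the \emph{$\Lambda$-label} of the vertex $(P,x)$ is $x+\sigma_{\Lambda,P}$. For every short line $L$ of type $1$, define the \emph{grid}
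\[
\Gamma(\Lambda,L)=\{(P,x):P\in\Lambda,\ x+\sigma_{\Lambda,P}\in L\}.
\]
It has $qQ$ vertices. Choose one of them uniformly at random as the \emph{center} of the grid. All these choices are independent. A subset of the grid is \emph{transversal} if its vertices lie in distinct fibers and have distinct $\Lambda$-labels. The outer edges \emph{on $\Lambda$} are the transversal $k$-subsets of the grids $\Gamma(\Lambda,L)$ that contain the center of their grid.

\subsection{Structural results}

\begin{proposition}\label{prop:free}
For every outcome of the random choices, $H$ has no loose triangle.
\end{proposition}

\begin{proof}
Suppose that three edges form a loose triangle, and let $v_i=(P_i,x_i)$, $i=1,2,3$, be their pairwise intersections. Each of the three edges contains two of these vertices. It is inner if these two vertices are in the same fiber, and outer otherwise. We apply Lemma~\ref{lem:geom}(i) in each of three cases.

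If $P_1=P_2=P_3$, then all three edges are inner, and $x_1,x_2,x_3$ are pairwise joined by the short lines that carry them. These lines coincide. So all three edges contain the same center, which is impossible in a loose triangle.

If $P_1,P_2,P_3$ are distinct, then all three edges are outer, and their long lines coincide. Call this line $\Lambda$. As outer edges are transversal, the $\Lambda$-labels of $v_1,v_2,v_3$ are distinct. So the short lines of the three grids coincide as well, and again all three edges contain the same center.

In the remaining case we may assume that $P_1=P_2\ne P_3$. The edge through $v_1$ and $v_2$ is inner. The other two are outer edges on the line $\Lambda$ through $P_1$ and $P_3$. Let $c_i$ be the $\Lambda$-label of $v_i$. Since $v_1$ and $v_2$ receive the same shift, $c_1-c_2=x_1-x_2$. So $c_1$ and $c_2$ are distinct points on a short line of type $0$. The point $c_3$ differs from both, and it is joined to each of them by a short line of type $1$. These three lines cannot coincide, a contradiction.
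\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Fix a set $I\subseteq V$ of size $t$. Put $I_P=\{x:(P,x)\in I\}$ and $w(P)=|I_P|$. If $w(P)\ge m$ for some $P$, then $I$ contains an inner edge. So we assume that $w(P)<m$ for all $P$.

Call a long line $\Lambda$ \emph{rich} if $w(\Lambda)\ge Km/2$. There are $Q^3$ long lines, and the average of $w(\Lambda)$ is $t/Q^2=Km$. By Lemma~\ref{lem:var} with $h=2$, the number of long lines that are not rich is at most
\begin{equation}\label{eq:rich}
\frac{2Q\cdot mt}{(Km/2)^2}=\frac{8Q^3}{K}\le\frac{Q^3}{2}.
\end{equation}

\begin{proposition}\label{prop:rich}
If $\Lambda$ is rich, then $I$ contains an outer edge on $\Lambda$ with probability at least $q^4/(8KQ)$.
\end{proposition}

\begin{proof}
For $z\in\cD_1$, put $\xi_z=q^{-3}\sum_{P\in\Lambda}\ell_z(I_P)$. Each $\xi_z$ is at most $\xi:=w(\Lambda)/q^3$. By Lemma~\ref{lem:proj}, the average of $\xi_z$ over $\cD_1$ is at least $\xi/(2k+4)$. Hence at least $|\cD_1|/(4k+8)\ge q^2/K$ directions $z\in\cD_1$ satisfy
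\[
\xi_z\ge\frac{\xi}{4k+8}\ge\frac{Kk}{4k+8}=2k.
\]

Let $L$ be a short line in one of these directions $z$. Call $L$ \emph{good} if $I\cap\Gamma(\Lambda,L)$ contains a transversal $k$-set. This event depends only on the shifts, and we claim that it has probability at least $1/4$.

Call $P\in\Lambda$ \emph{active} if $I_P+\sigma_{\Lambda,P}$ meets $L$. The points of $\Lambda$ are active independently, with probabilities $\ell_z(I_P)/q^3$. The number of active points therefore has mean $\xi_z\ge2k\ge 6$ and variance at most $\xi_z$. By Chebyshev's inequality, it is less than $k$ with probability at most $4/\xi_z\le2/3$.

Condition on a set of at least $k$ active points, and take $k$ of them. For each, choose a random element of $L\cap(I_P+\sigma_{\Lambda,P})$. The conditional distribution of $\sigma_{\Lambda,P}$ is invariant under adding multiples of $z$. So the $k$ chosen elements are independent and uniform on $L$. They are distinct with probability at least $1-k^2/q\ge3/4$, and in that case $L$ is good. This proves the claim.

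Let $g$ be the number of good short lines of type $1$. We have shown that $\mE g\ge(q^2/K)\,q^3/4=q^5/(4K)$. Now fix the shifts, and fix a transversal $k$-subset of $I$ in the grid of each good line. Each of these $k$-sets contains the center of its grid with probability at least $1/(qQ)$, and these events are independent. Since $g\le q^5\le qQ$, at least one of the $k$-sets is an edge with probability at least $1-e^{-g/(qQ)}\ge g/(2qQ)$. Taking the expectation over the shifts completes the proof.
\end{proof}

The choices for different long lines are independent. By \eqref{eq:rich} and Proposition~\ref{prop:rich}, followed by \eqref{eq:mt} and \eqref{eq:primes}, the set $I$ is independent with probability at most
\[
\exp\Big(-\frac{Q^3}{2}\cdot\frac{q^4}{8KQ}\Big)=\exp\Big(-\frac{qt}{32kK^2}\Big)\le n^{-5t}.
\]
There are at most $(8n)^t$ sets of size $t$. So for some outcome $\alpha(H)<t$. Together with Proposition~\ref{prop:free}, this proves Theorem~\ref{thm:lower}.\qed

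\section{Key lemma and a proof of Theorem~\ref{thm:tech}}\label{sec:key}

The key lemma concerns a $3$-graph $H$ together with a graph $G$ on the same vertex set, which records the pairs that may lie in several edges. We say that $(H,G)$ is \emph{clean} if the following conditions hold.
\begin{enumerate}[(C1)]
\item No three members of $H\cup G$ form a loose triangle.
\item Every pair that lies in two edges of $H$ belongs to $G$.
\item If $v,u,w,u',w'$ are distinct vertices and $vuw$, $u'uw$ and $vu'w'$ are edges of $H$, then $vu'\in G$.
\end{enumerate}
These conditions put no upper bound on the degree of a pair in $G$.

\begin{lemma}\label{lem:key}
Let $d$ be sufficiently large and let $(H,G)$ be clean. If $H$ has $n$ vertices and maximum degree at most $d$, then
\[
\alpha(H)\ge\frac{n}{3000}\sqrt{\frac{\log d}{d}}.
\]
\end{lemma}

We obtain a clean pair by sampling vertices, as in \cite{DLR}.

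\begin{proof}[Proof of Theorem~\ref{thm:tech}]
By \eqref{eq:spencer}, we may assume that $d$ is large. Let $G$ consist of the pairs that lie in at least four edges of $H$. Then (C1) holds. Indeed, if a loose triangle in $H\cup G$ uses a pair from $G$, then it has at most three further vertices, so the pair can be replaced by an edge of $H$ that avoids them. Repeating this would produce a loose triangle in $H$.

Note that $3|H|\le nd$. Consider the following configurations.
\begin{enumerate}[(a)]
\item A pair of degree more than $d^{0.6}$. There are at most $nd^{0.4}$ of these, each on two vertices.
\item Two edges that share a pair outside $G$. There are at most $nd$ of these, each on four vertices.
\item Three edges $vuw$, $u'uw$, $vu'w'$ on five vertices, with $vu'\notin G$ and $\deg_H(uw)\le d^{0.6}$. There are at most $2nd$ choices for $(v,u,w)$, then at most $d^{0.6}$ for $u'$, and at most three for $w'$. This gives at most $6nd^{1.6}$ configurations.
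\end{enumerate}
Put $p=d^{-0.45}$ and $d'=4p^2d=4d^{0.1}$. Form $U_0$ by taking each vertex independently with probability $p$. The expected number of these configurations inside $U_0$ is at most
\[
pn\big(pd^{0.4}+p^3d+6p^4d^{1.6}\big)=pn\big(d^{-0.05}+d^{-0.35}+6d^{-0.2}\big)\le\frac{pn}{4}.
\]
By Markov's inequality, the expected number of vertices of degree more than $d'$ in $H[U_0]$ is at most $p^3nd/d'=pn/4$. Delete these vertices, and delete one vertex from each configuration inside $U_0$. For some outcome, the remaining set $U$ has at least $pn/2$ vertices.

The pair $(H[U],G[U])$ is clean: (C2) holds because of (b), and (C3) holds because of (a) and (c). By Lemma~\ref{lem:key},
\[
\alpha(H)\ge\frac{pn}{6000}\sqrt{\frac{\log d'}{d'}}=\Omega\Big(n\sqrt{\frac{\log d}{d}}\Big).\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:proofkey}

\subsection{A deletion lemma}

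For distributions $\pi$ and $\nu$ on a finite set, let
\[
\KL(\pi\|\nu)=\sum_A\pi(A)\log\frac{\pi(A)}{\nu(A)}
\]
be their relative entropy, where terms with $\pi(A)=0$ vanish. We write $\kl(r,p)$ for the relative entropy of Bernoulli distributions with means $r$ and $p$. Relative entropy is nonnegative, is convex, and satisfies the chain rule (see \cite[Chapter 2]{CT}). For any real function $f$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\log\sum_{A:\,\pi(A)>0}\nu(A)e^{-f(A)}\ge-\KL(\pi\|\nu)-\mE_\pi f.
\end{equation}
For Bernoulli distributions and $f(x)=x$, this yields $\kl(r,p)+r\ge-\log(1-p+p/e)$. Hence
\begin{equation}\label{eq:bern}
p\le2\big(\kl(r,p)+r\big).
\end{equation}

Let $\nu$ be the distribution of a random subset $I$ of $V$, and let $N\subseteq V$. We say that $\nu$ is \emph{almost product on $N$} if the following holds for every value $O$ of $I\setminus N$ that has positive probability. Given $I\setminus N=O$, the probability that $I\cap N=J$ is proportional to
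\[
e^{-\Phi(J)}\prod_{u\in J}\lambda_u,
\]
where $0\le\lambda_u\le1$ and $0\le\Phi(J\cup\{u\})-\Phi(J)\le1$ for all $u\in N$ and $J\subseteq N$. The numbers $\lambda_u$ and the function $\Phi$ may depend on $O$.

The next lemma applies to an arbitrary distribution $\pi$, and this will allow us to use it twice in succession.

\begin{lemma}[Deletion Lemma]\label{lem:del}
Let $\nu$ be almost product on $N$, and let $\cL$ be a family of subsets of $V$, each of which meets $N$. Let $I$ be a random set with distribution $\pi$, where $\KL(\pi\|\nu)<\infty$. Then there is a random set $I^*\subseteq I$ that contains no member of $\cL$ and whose distribution $\pi^*$ satisfies
\[
\KL(\pi^*\|\nu)\le9\KL(\pi\|\nu)+8\,\mE|\cL[I]|.
\]
\end{lemma}

\begin{proof}
Order $N$ linearly. Call $u\in N$ \emph{marked} if some $S\in\cL$ has $u$ as its last vertex in $N$ and satisfies $S\setminus\{u\}\subseteq I$. Let $I^*$ be the set of vertices of $I$ that are not marked. Then $I^*$ contains no member of $\cL$, and $I$ has at most $|\cL[I]|$ marked vertices.

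We have $I^*\setminus N=I\setminus N$. By the chain rule, it is enough to prove the inequality conditionally on each value of this set. So fix that value, and regard $\nu$, $\pi$ and $\pi^*$ as distributions on subsets of $N$. Put $J=I\cap N$ and $J^*=I^*\cap N$, and let $J_{<u}$ and $J^*_{<u}$ be their parts before $u$. Both $J^*_{<u}$ and the event that $u$ is marked are determined by $J_{<u}$. Define the following functions of $J_{<u}$:
\[
r_u=\pi(u\in J\mid J_{<u}),\qquad p_u=\nu(u\in J\mid J_{<u}).
\]
All expectations below are with respect to $\pi$.

We first show that
\begin{equation}\label{eq:del1}
\KL(\pi^*\|\nu)\le\KL(\pi\|\nu)+\mE\sum_{u\text{ marked}}\lambda_u.
\end{equation}
Let $\omega$ be the product distribution that includes each $u$ with probability $a_u=\lambda_u/(1+\lambda_u)$. By the chain rule, $\KL(\pi\|\omega)=\sum_u\mE\kl(r_u,a_u)$. Given $J_{<u}$, the probability that $u\in J^*$ is $0$ if $u$ is marked, and $r_u$ otherwise. Note that $\kl(0,a_u)=\log(1+\lambda_u)\le\lambda_u$. By the chain rule and convexity,
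\begin{align*}
\KL(\pi^*\|\omega)&=\sum_u\mE\kl\big(\mathbb P(u\in J^*\mid J^*_{<u}),a_u\big)\le\sum_u\mE\kl\big(\mathbb P(u\in J^*\mid J_{<u}),a_u\big)\\
&\le\KL(\pi\|\omega)+\mE\sum_{u\text{ marked}}\lambda_u.
\end{align*}
Since $\nu$ is proportional to $e^{-\Phi}\omega$, there is a constant $c$ with
\[
\KL(\pi\|\nu)=\KL(\pi\|\omega)+\mE\Phi(J)+c\qquad\text{and}\qquad\KL(\pi^*\|\nu)=\KL(\pi^*\|\omega)+\mE\Phi(J^*)+c.
\]
As $\Phi(J^*)\le\Phi(J)$, we obtain \eqref{eq:del1}.

It remains to bound the sum in \eqref{eq:del1}. Under $\nu$, given the status of all other vertices, $u$ is present with probability at least $\lambda_u/(e+\lambda_u)\ge\lambda_u/4$. Averaging gives $p_u\ge\lambda_u/4$. By \eqref{eq:bern}, we have $\lambda_u\le8(\kl(r_u,p_u)+r_u)$. Therefore
\[
\mE\sum_{u\text{ marked}}\lambda_u\le8\sum_u\mE\kl(r_u,p_u)+8\,\mE\sum_{u\text{ marked}}r_u\le8\KL(\pi\|\nu)+8\,\mE|\cL[I]|.
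\]
In the last step we used the chain rule, and the fact that $\mE\sum_{u\text{ marked}}r_u$ is the expected number of marked vertices in $J$.
\end{proof}

\subsection{Construction of the distribution}

Let $(H,G)$, $n$ and $d$ be as in Lemma~\ref{lem:key}, and write $V=V(H)$. Put
\[
\delta=\sqrt{\frac{\log d}{d}},\qquad\eta=\frac1{3000},\qquad\rho=\eta\delta.
\]
Suppose for a contradiction that $\alpha(H)\le\rho n$.

Let $H_2$ be the set of pairs that lie in more than $1/\delta$ edges of $H$. Let $H_3$ be the set of edges of $H$ that contain no pair of $H_2$. By (C2), we have $H_2\subseteq G$. Every vertex lies in at most $2d\delta$ pairs of $H_2$, and every pair lies in at most $1/\delta$ edges of $H_3$.

Let $\cI$ be the family of sets that contain no member of $H_2\cup H_3$. These sets are independent in $H$, so each has at most $\rho n$ vertices. For $I\subseteq V$ and $v\in V$, define
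\[
B(I)=\sum_{uw\in\binom I2}\deg_{H_3}(uw),\qquad c_v(I)=\sum_{u\in I\setminus\{v\}}\deg_{H_3}(uv).
\]
Let $\cL_v=\{e\setminus\{v\}:v\in e\in H_2\cup H_3\}$ be the link of $v$, and put $b_v(I)=|\cL_v[I]|$. If $I\in\cI$ and $v\notin I$, then
\begin{equation}\label{eq:add}
I\cup\{v\}\in\cI\iff b_v(I)=0,\qquad\text{and}\qquad B(I\cup\{v\})=B(I)+c_v(I).
\end{equation}
As in \cite{VW}, we choose $I\in\cI$ with probability
\[
\mu(I)=\frac{e^{-\delta B(I)}}{Z},\qquad\text{where }Z=\sum_{A\in\cI}e^{-\delta B(A)}\ge1.
\]
Removing a vertex from $I$ does not decrease $\mu(I)$, so $\mu(v\notin I)\ge1/2$ for every $v$. Let $\nu_v$ be the distribution $\mu$ conditioned on $v\notin I$. Then
\begin{equation}\label{eq:nu}
\nu_v(A)\le2\mu(A)\qquad\text{for every }A\subseteq V.
\end{equation}

\subsection{Proof scheme}

Put $\kappa_v=\mE_\mu(b_v+\delta c_v)$. This number measures the obstacles to adding $v$ to the random set. We proceed in three steps.
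\begin{description}
\item[Step 1] The average of $\kappa_v$ over $v\in V$ is at most $5\eta\log d$.
\item[Step 2] For each $v$, there are two sets on which $\nu_v$ is almost product and whose union meets every member of $\cL_v$.
\item[Step 3] For each $v$, we have $\mu(v\in I)\ge\frac12e^{-144\kappa_v}$.
\end{description}
Steps 1 and 3 together will make $I$ too large.

\subsection{Step 1}

The entropy of $\mu$ equals $\delta\,\mE_\mu B+\log Z$, and it is at most $\log|\cI|$. Since $Z\ge1$ and $d$ is large,
\[
\delta\,\mE_\mu B\le\log\sum_{j\le\rho n}\binom nj\le\rho n\log\frac e\rho\le\rho n\log d.
\]
Thus $\mE_\mu B\le\eta n\log d$. For every $I\in\cI$, double counting gives
\[
\sum_vb_v(I)\le2d\delta|I|+B(I)\qquad\text{and}\qquad\sum_vc_v(I)\le2d|I|.
\]
As $|I|\le\rho n$ and $d\delta\rho=\eta\log d$, we conclude that
\begin{equation}\label{eq:step1}
\frac1n\sum_v\kappa_v\le4d\delta\rho+\eta\log d=5\eta\log d.
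\end{equation}

\subsection{Step 2}

Fix $v\in V$. Let $N_1$ be the neighborhood of $v$ in $G$. Let $\cL^1$ consist of the members of $\cL_v$ that meet $N_1$, and put $\cL^2=\cL_v\setminus\cL^1$. Since $H_2\subseteq G$, every member of $\cL^2$ is a pair $uw$ with $vuw\in H_3$ and $vu,vw\notin G$. By (C2), these pairs are pairwise disjoint. Let $N_2$ consist of one vertex from each of them.

\begin{claim}\label{cl:two}
Every member of $H_2\cup H_3$ with at least two vertices in $N_1$ contains $v$. No member of $H_2\cup H_3$ has two vertices in $N_2$.
\end{claim}

\begin{proof}
Let $e\in H_2\cup H_3$. If $e$ contains distinct $u,u'\in N_1$ but not $v$, then $e$, $vu$ and $vu'$ form a loose triangle, contrary to (C1).

Now suppose that $e$ contains distinct $u,u'\in N_2$, and let $uw$ and $u'w'$ be the corresponding members of $\cL^2$. We have $v\notin e$, since otherwise $vu$ would lie in the two edges $vuu'$ and $vuw$, contrary to (C2). If $e$ contains neither $w$ nor $w'$, then $e$, $vuw$ and $vu'w'$ form a loose triangle. So by symmetry we may assume that $e=u'uw$. Then (C3) gives $vu'\in G$, which contradicts $u'w'\in\cL^2$.
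\end{proof}

\begin{proposition}\label{prop:product}
The distribution $\nu_v$ is almost product on $N_1$ and on $N_2$.
\end{proposition}

\begin{proof}
Let $N$ be $N_1$ or $N_2$, and let $O\in\cI$ be disjoint from $N\cup\{v\}$. Let $J\subseteq N$. By Claim~\ref{cl:two}, a member of $H_2\cup H_3$ inside $O\cup J$ has at most one vertex in $J$. So $O\cup J\in\cI$ if and only if $b_u(O)=0$ for all $u\in J$. Also,
\[
B(O\cup J)=B(O)+\sum_{u\in J}c_u(O)+B(J).
\]
Hence the conditional distribution has the required form, with $\Phi(J)=\delta B(J)$ and
\[
\lambda_u=\begin{cases}e^{-\delta c_u(O)}&\text{if }b_u(O)=0,\\0&\text{otherwise.}\end{cases}
\]
By Claim~\ref{cl:two} again, every edge of $H_3$ with two vertices in $N$ contains $v$. Therefore, for $u\in N$,
\[
0\le\Phi(J\cup\{u\})-\Phi(J)\le\delta\deg_{H_3}(uv)\le1.\qedhere
\]
\end{proof}

\subsection{Step 3}

Keep $v$ fixed, and let $I_0$ be a random set with distribution $\nu_v$. Apply Lemma~\ref{lem:del} to $I_0$ with $\nu=\nu_v$, $N=N_1$ and $\cL=\cL^1$. We obtain a set $I_1\subseteq I_0$ that contains no member of $\cL^1$ and whose distribution $\pi_1$ satisfies
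\[
\KL(\pi_1\|\nu_v)\le8\,\mE|\cL^1[I_0]|.
\]
Apply the lemma again, now to $I_1$, with $\nu=\nu_v$, $N=N_2$ and $\cL=\cL^2$. We obtain a set $I_2\subseteq I_1$ with $v\notin I_2$ and $b_v(I_2)=0$. By \eqref{eq:nu}, its distribution $\pi_2$ satisfies
\[
\KL(\pi_2\|\nu_v)\le72\,\mE|\cL^1[I_0]|+8\,\mE|\cL^2[I_1]|\le72\,\mE\, b_v(I_0)\le144\,\mE_\mu b_v.
\]
Since $I_2\subseteq I_0$, we also have $\mE_{\pi_2}c_v\le2\,\mE_\mu c_v$.

By \eqref{eq:add}, the vertex $v$ can be added to every set in the support of $\pi_2$. Using \eqref{eq:nu} and then \eqref{eq:jensen}, we get
\begin{align}
\mu(v\in I)&\ge\sum_{A:\,\pi_2(A)>0}\mu(A)e^{-\delta c_v(A)}\ge\frac12\sum_{A:\,\pi_2(A)>0}\nu_v(A)e^{-\delta c_v(A)}\notag\\
&\ge\frac12\exp\big(-\KL(\pi_2\|\nu_v)-\delta\,\mE_{\pi_2}c_v\big)\ge\frac12e^{-144\kappa_v}.\label{eq:step3}
\end{align}

\subsection{Completing the proof}

We average \eqref{eq:step3} over $v$, and we use the convexity of the exponential function together with \eqref{eq:step1}. This gives
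\[
\rho\ge\frac{\mE_\mu|I|}{n}=\frac1n\sum_v\mu(v\in I)\ge\frac12e^{-720\eta\log d}=\frac12d^{-0.24}.
\]
But $\rho\le\sqrt{\log d/d}$, which is smaller than $\frac12d^{-0.24}$ when $d$ is large. This contradiction proves Lemma~\ref{lem:key}.\qed

\begin{thebibliography}{99}

\bibitem{AKPSS} M.~Ajtai, J.~Koml\'os, J.~Pintz, J.~Spencer and E.~Szemer\'edi, \emph{Extremal uncrowded hypergraphs}, J. Combin. Theory Ser. A \textbf{32} (1982), 321--335.

\bibitem{AKS} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi, \emph{A note on Ramsey numbers}, J. Combin. Theory Ser. A \textbf{29} (1980), 354--360.

\bibitem{Alon} N.~Alon, \emph{Independence numbers of locally sparse graphs and a Ramsey type problem}, Random Structures Algorithms \textbf{9} (1996), 271--278.

\bibitem{BDM} A.~Basu, A.~Dhawan and A.~Methuku, \emph{Ramsey numbers of loose triangles versus cliques}, arXiv:2611.16957.

\bibitem{CJMS} M.~Campos, M.~Jenssen, M.~Michelen and J.~Sahasrabudhe, \emph{A new lower bound for the Ramsey numbers $R(3,k)$}, arXiv:2505.13371.

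\bibitem{CM15} J.~Cooper and D.~Mubayi, \emph{List coloring triangle-free hypergraphs}, Random Structures Algorithms \textbf{47} (2015), 487--519.

\bibitem{CM16} J.~Cooper and D.~Mubayi, \emph{Coloring sparse hypergraphs}, SIAM J. Discrete Math. \textbf{30} (2016), 1165--1180.

\bibitem{CT} T.~M.~Cover and J.~A.~Thomas, \emph{Elements of Information Theory}, second edition, Wiley, 2006.

\bibitem{DLR} R.~A.~Duke, H.~Lefmann and V.~R\"odl, \emph{On uncrowded hypergraphs}, Random Structures Algorithms \textbf{6} (1995), 209--212.

\bibitem{ER} P.~Erd\H os and R.~Rado, \emph{Intersection theorems for systems of sets}, J. London Math. Soc. \textbf{35} (1960), 85--90.

\bibitem{HHKP} Z.~Hefty, P.~Horn, D.~King and F.~Pfender, \emph{Improving $R(3,k)$ in just two bites}, preprint, 2025.

\bibitem{Kim} J.~H.~Kim, \emph{The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$}, Random Structures Algorithms \textbf{7} (1995), 173--207.

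\bibitem{KMV} A.~Kostochka, D.~Mubayi and J.~Verstra\"ete, \emph{Hypergraph Ramsey numbers: triangles versus cliques}, J. Combin. Theory Ser. A \textbf{120} (2013), 1491--1507.

\bibitem{LP} L.~Li and L.~Postle, \emph{The chromatic number of triangle-free hypergraphs}, arXiv:2202.02839.

\bibitem{Mer} A.~M\'eroueh, \emph{The Ramsey number of loose cycles versus cliques}, arXiv:1504.03668.

\bibitem{MS} D.~Mubayi and A.~Suk, \emph{A survey of hypergraph Ramsey problems}, arXiv:1707.04229.

\bibitem{NV} J.~Nie and J.~Verstra\"ete, \emph{Ramsey numbers for non-trivial Berge cycles}, arXiv:2102.03720.

\bibitem{PT} S.~E.~Payne and J.~A.~Thas, \emph{Finite Generalized Quadrangles}, second edition, European Mathematical Society, 2009.

\bibitem{RSZ} V.~R\"odl, M.~Sales and Y.~Zhao, \emph{Independence number of hypergraphs under degree conditions}, Random Structures Algorithms \textbf{63} (2023), 821--863.

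\bibitem{Sh} J.~B.~Shearer, \emph{On the independence number of sparse graphs}, Random Structures Algorithms \textbf{7} (1995), 269--271.

\bibitem{Sp} J.~Spencer, \emph{Tur\'an's theorem for $k$-graphs}, Discrete Math. \textbf{2} (1972), 183--186.

\bibitem{VW} J.~Verstra\"ete and C.~Wilson, \emph{Independent sets in hypergraphs}, Random Structures Algorithms \textbf{68} (2026); arXiv:2409.19908.

\end{thebibliography}

\end{document}
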